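# Degenerate Expansion of the Soft Maximum and Its Application to Stochastic Planning and Laconic Proofs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be the value of a Markov decision process or turn-based zero-sum game with $H$ stages, $K$ actions and an arbitrary state space, accessible only through a simulator. We ask how many simulator calls are needed to estimate $V$ within $\varepsilon$. For fixed $K$ and $\varepsilon$, the known upper bounds grow faster than any exponential in $H$, while the lower bound is $K^H$. We prove that $\varepsilon^{-2}\{CK\log^3K\log^2(1/\varepsilon)\}^H$ calls suffice. The main tool is the high-order degenerate statistical expansion of Zhou, Li and Zhang. At a random order, it gives an exactly unbiased estimator of the soft maximum that needs only a variance bound on its input and returns a variance bound on its output. It can therefore be iterated through all stages along a path of decreasing temperatures. For discount factor $\gamma$, we obtain the sample complexity $\varepsilon^{-\Theta(1+\log K/\log(1/\gamma))}$ with universal constants in the exponent. We also show that every language with a public-coin interactive proof in which the prover sends $b$ bits is decidable in randomized time $2^{O(b)}\mathrm{poly}(n)$. This improves the bound $2^{O(b\log b)}\mathrm{poly}(n)$ of Goldreich and Håstad and answers their question from 1998.

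## 1. Introduction

Consider the recursion

$$
V_H=0,\qquad V_h(s)=\operatorname*{opt}_{1\le a\le K_h}\ \mathbb E_{h,s,a}\big[R+\gamma V_{h+1}(S')\big],\qquad h=0,\dots,H-1. \tag{1.1}
$$

Here $0<\gamma\le1$, $K_h\ge2$, and $s$ ranges over an arbitrary state space. Each state has a known sign $o(s)$, and opt is the maximum if $o(s)=1$ and the minimum if $o(s)=-1$. The law of the reward $R\in[0,1]$ and the next state $S'$ is unknown. One call to a simulator at $(h,s,a)$ returns an independent draw of $(R,S')$. Our goal is to estimate $V_0(s_0)$ with a number of calls that does not depend on the state space.

This problem has two separate histories. In reinforcement learning it is the planning problem of Kearns, Mansour and Ng [14]. In complexity theory, $V_0(s_0)$ is the largest probability with which a prover can make a verifier accept, and its estimation was studied by Goldreich and Håstad [10].

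Both papers use the plug-in estimator, which replaces each expectation in (1.1) by an average over $w$ simulated successors, at a cost of about $(Kw)^H$ calls when $K_h=K$. Near a tie, the maximum of sample means has a bias proportional to their standard error. These biases add up over the stages, so $w$ is taken polynomial in $H/\varepsilon$ and the cost is $(KH/\varepsilon)^{O(H)}$. With deterministic transitions and rewards, $O(K^H)$ calls suffice. The question is whether random transitions force the additional factor $H^{\Theta(H)}$.

### 1.1 Related works

For discounted problems, [14] gave an upper bound that is quasi-polynomial in $1/\varepsilon$ and a lower bound of the form $\varepsilon^{-\Omega(1/\log(1/\gamma))}$. Polynomial bounds were later obtained for open-loop planning [4], and under conditions on the number of successors or on the gaps between actions [12, 22].

Beck, Jentzen, Kleinberg and Kruse [1] obtained a polynomial bound without such conditions, by combining multilevel Monte Carlo [9] with fixed-point iteration as in [7]. The branching factor of their scheme grows polynomially in $(1-\gamma)^{-1}$. As $\gamma\to1$, the resulting exponent of $1/\varepsilon$ has order

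$$
\frac{1}{1-\gamma}\,\log\frac{K}{1-\gamma}. \tag{1.2}
$$

This is the discounted counterpart of $(KH)^{O(H)}$.

A second line of work replaces the maximum by a soft maximum. Grill et al. [13] linearize it around a pilot estimate and estimate the entropy-regularized value with $\tilde O(\varepsilon^{-4})$ calls. Meunier, Reisinger and Zhang [17] treat the regularized problem by multilevel methods. In both, the temperature is fixed and the constants depend on it. Approximating (1.1) requires a temperature of order $\varepsilon/H$.

Randomized telescoping sums remove bias exactly [3, 16, 19]. They have been applied to optimal stopping [24] and to nested expectations [21] of fixed depth. Those analyses give up some integrability at each level of nesting and do not yield a bound of the form $C^H$.

Goldreich and Håstad [10] showed that a public-coin proof with $b$ prover bits yields a randomized algorithm with running time $2^{O(b\log b)}\mathrm{poly}(n)$. For private coins they obtained the same bound with an NP oracle. With $r$ prover messages the bound is $\mathrm{poly}(2^b,r^r,n)$; see also [11]. They asked whether time exponential in $b$ suffices. To our knowledge this has remained open.

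Our tool comes from functional estimation. Zhou, Li and Zhang [23] estimate $f(\theta)$ by a Taylor expansion in which powers of the noise are replaced by $U$-statistics. The error is then a sum of completely degenerate terms and an explicit remainder, and the variance of each degenerate term involves only second moments of the noise. For nonsmooth $f$, they smooth first and let the order grow. Expansions around an independent pilot appear in [5, 15], and Taylor series of random order in [6].

### 1.2 Our contribution

We remove the factor $H^{\Theta(H)}$ in two steps.

First, the expansion of [23], taken at a random order, estimates the soft maximum without bias from $O(\log K)$ noisy copies of its argument on average. It requires only that the noise be a small constant multiple of the temperature in $L_2$.

Second, the value at the next state fluctuates on a much larger scale than the temperature. We write it as a sum of small increments along a path of regularized problems. Exact unbiasedness makes each recursive estimator target a prescribed point of this path, so the increments stay small at every depth. Paths of this kind are familiar from the estimation of partition functions [8, 20]. Here one path is shared by all stages, and this keeps the average branching factor independent of $H$.

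Section 2 develops the expansion. Section 3 defines the estimator and bounds its risk and cost. Section 4 determines the exponent of the planning problem up to a universal constant, and to first order as $K\to\infty$. Section 5 answers the question of [10]. All proofs are in Section 6. We do not determine the best constant in the exponent for fixed $K$, and we have not optimized the numerical constants.

### 1.3 Preliminaries and notations

All functions of the state are assumed measurable. Let $\bar V_h$ solve (1.1) with every opt replaced by a maximum. We normalize the rewards so that

$$
\bar V_h(s)\le1\quad\text{for all }h,s. \tag{1.3}
$$

Our algorithms call the simulator only at $s_0$ and at states returned by earlier calls.

On $\mathbb R^K$, $\|\cdot\|$ is the maximum norm. For a $j$-linear form $F$, let $\|F\|$ be the supremum of $|F[v_1,\dots,v_j]|$ over $\|v_i\|\le1$. We apply $F$ to tensors by linearity. Logarithms are natural unless a base is shown. The letter $C$ and the constants implicit in $\lesssim$ and $\asymp$ are universal.

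## 2. Degenerate expansion of the soft maximum

For $q\in\mathbb R^K$, $K\ge2$, let

$$
G(q)=\log\Big(\frac1K\sum_{a=1}^Ke^{q_a}\Big).
$$

Throughout this section we observe i.i.d. copies of $x=q+\xi$, where

$$
\xi_1,\dots,\xi_K\ \text{are independent},\qquad \mathbb E\xi_a=0,\qquad \mathbb E\xi_a^2\le\sigma^2. \tag{2.1}
$$

Given copies $x^1,\dots,x^\ell$ and a centre $z\in\mathbb R^K$, define for $j\le\ell$

$$
\bar u^{(j)}(z)=\frac{(\ell-j)!}{\ell!}\sum_{i_1,\dots,i_j\ \mathrm{distinct}}(x^{i_1}-z)\otimes\cdots\otimes(x^{i_j}-z).
$$

The tensors $\bar\xi^{(j)}=\bar u^{(j)}(q)$ are completely degenerate and have mean zero for $j\ge1$. The expansion of order $m\le\ell$ is

$$
\widehat G_m(z)=G(z)+\sum_{j=1}^m\frac{G^{(j)}(z)[\bar u^{(j)}(z)]}{j!}. \tag{2.2}
$$

Its mean is the Taylor polynomial of $G$ at $z$, evaluated at $q$. In particular, the mean does not depend on $\ell$.

**Lemma 2.1.** *For every $j\ge1$ and $y\in\mathbb R^K$, $\|G^{(j)}(y)\|\le7^jj!$. Under (2.1), every $j$-linear form $F$ satisfies $\|F[\bar\xi^{(j)}]\|_{L_2}\le\sigma^j\|F\|$.*

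The identity in the next proposition is that of [23, Section 2], with the sample mean replaced by an arbitrary centre. The bound on the remainder does not depend on $K$.

**Proposition 2.2.** *Under (2.1), for every fixed $z$,*

$$
\widehat G_m(z)=G(q)+\sum_{j=1}^m\frac{G^{(j)}(q)[\bar\xi^{(j)}]}{j!}-\mathrm{Rem}_m(z),\qquad
\|\mathrm{Rem}_m(z)\|_{L_2}\le\{7(\sigma+\|q-z\|)\}^{m+1}. \tag{2.3}
$$

The centre enters (2.3) only through the remainder. Two expansions of consecutive orders computed from the same observations are therefore exponentially close, even if their centres differ.

### 2.1 Randomizing the order

The remainder involves high moments of the centre, which we obtain from medians as in [18]. Put

$$
M_m=4m+2\lceil\log_2K\rceil+3.
$$

Draw $L$ with $\mathbb P(L=\ell)=p_\ell=3\cdot4^{-\ell}$, $\ell\ge1$. Given $L=\ell$, draw $M_\ell$ pilot copies of $x$ and $\ell$ further copies $x^1,\dots,x^\ell$. For $m\le\ell$, let $z_m$ be the coordinatewise median of the first $M_m$ pilot copies. Define

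$$
\Delta_\ell=\widehat G_\ell(z_\ell)-\widehat G_{\ell-1}(z_{\ell-1}),\qquad
\widetilde G=G(z_0)+\Delta_L/p_L, \tag{2.4}
$$

where both expansions use $x^1,\dots,x^\ell$.

**Proposition 2.3.** *If (2.1) holds with $\sigma=1/300$, then*

$$
\mathbb E\widetilde G=G(q),\qquad \operatorname{Var}(\widetilde G)\le1.
$$

*The expected number of copies is $O(\log K)$. Given the copies, $\widetilde G$ is computed in $O(K3^L+KM_L^2)$ arithmetic operations, counting exponentials and logarithms.*

The hypothesis and the conclusion both concern second moments only. Averaging a constant number of outputs therefore restores the hypothesis for the next stage.

## 3. Risk and cost bounds

Let

$$
\Lambda=\max\Big\{1,\ \max_h\sum_{l=h}^{H-1}\gamma^{l-h}\log K_l\Big\}.
$$

For $\tau>0$, define $\Phi_{s,\tau}(q)=o(s)\,\tau\,G(o(s)q/\tau)$. Its limit $\Phi_{s,0}$ as $\tau\downarrow0$ is the operator opt at $s$. For integers $t\ge0$, put

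$$
u_t=e^{-t/\Lambda},\qquad \rho_t=1-u_t,\qquad \tau_t=u_t/\Lambda .
$$

The $t$-th regularized problem multiplies the rewards by $\rho_t$ and has temperature $\tau_t$:

$$
U_H^t=0,\qquad U_h^t(s)=\Phi_{s,\tau_t}\big(q_h^t(s)\big),\qquad
q_h^t(s)_a=\mathbb E_{h,s,a}\big[\rho_tR+\gamma U_{h+1}^t(S')\big]. \tag{3.1}
$$

**Lemma 3.1.** *We have $U_h^0=0$ and $0\le U_h^t\le1$. For $t\ge1$ and all $h,s$,*

$$
\rho_t-\rho_{t-1}\le2\tau_t,\qquad |U_h^t(s)-U_h^{t-1}(s)|\le4\tau_t,\qquad |U_h^t(s)-V_h(s)|\le2u_t .
$$

Given an accuracy $0<\varepsilon\le1/2$, set

$$
T=\lceil\Lambda\log(12/\varepsilon)\rceil,\qquad \theta=\frac H{H+T},\qquad A=10^7.
$$

Choose integer sample sizes $w_j$ with

$$
A\theta^{-1}e^{(2/\Lambda+\theta)j}\le w_j\le2A\theta^{-1}e^{(2/\Lambda+\theta)j},\qquad j\ge0. \tag{3.2}
$$

The estimator $Y_h^t(s)$ is defined recursively, and every call uses fresh randomness. It equals $0$ if $h=H$ or $t=0$. Otherwise it is built as follows.

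1. An *increment of index $i$* for action $a$ draws $(R,S')$ at $(h,s,a)$ and returns
$$
D_i=(\rho_i-\rho_{i-1})R+\gamma\{Y_{h+1}^i(S')-Y_{h+1}^{i-1}(S')\}.
$$
2. A *copy* of $x\in\mathbb R^{K_h}$ has independent coordinates $x_a=\sum_{i=1}^t\bar D_i$. Here $\bar D_i$ is the average of $w_{t-i}$ independent increments of index $i$ for action $a$.
3. Compute $\widetilde G$ in (2.4) from independent copies of $o(s)x/\tau_t$, and return $Y_h^t(s)=o(s)\tau_t\widetilde G$.

**Theorem 3.2.** *Assume (1.3). For all $h,s,t$,*

$$
\mathbb EY_h^t(s)=U_h^t(s),\qquad \operatorname{Var}Y_h^t(s)\le\tau_t^2. \tag{3.3}
$$

*Consequently $\|Y_0^T(s_0)-V_0(s_0)\|_{L_2}\le\varepsilon/4$. The expected number of simulator calls made by any $Y_h^T(s)$ is at most*

$$
B(\varepsilon)=\frac1{\varepsilon^2}\prod_{l=0}^{H-1}\Big\{CK_l\log K_l\,\Big(1+\frac{\Lambda\log(12/\varepsilon)}H\Big)^2\Big\}. \tag{3.4}
$$

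The sample size $w_j$ is large only when the index $t$ drops by a large amount $j$. Along any branch of the recursion these drops total at most $T$. The branching factor is thus governed by $T/H$, which stays bounded as $H$ grows when $K$ and $\varepsilon$ are fixed.

## 4. Sample complexity of planning

In this section $K_h=K$. The sample complexity is the least worst-case number of simulator calls with which the value can be estimated within $\varepsilon$, with probability at least $2/3$, in every instance. The lower bounds below are standard (compare [4, 14]) and hold already without minimizing states.

**Theorem 4.1.** *Let $N_H(\varepsilon)$ be the sample complexity for horizon $H$ and $\gamma=1$ under (1.3). For $0<\varepsilon\le1/12$,*

$$
\frac{K^H}{162\,\varepsilon^2}\le N_H(\varepsilon)\le\frac{\{CK\log^3K\,\log^2(1/\varepsilon)\}^H}{\varepsilon^2}.
$$

For fixed $\varepsilon$, this gives $\log N_H(\varepsilon)\asymp_\varepsilon H\log K$. Random transitions cost at most a fixed power of the price of searching a deterministic tree.

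Next consider the infinite-horizon problem with $\gamma<1$ and rewards in $[0,1-\gamma]$, so that values lie in $[0,1]$. Denote its sample complexity by $N_\gamma(\varepsilon)$.

**Theorem 4.2.** *For $0<\varepsilon\le1/12$,*

$$
\max\Big\{\frac{(2\varepsilon)^{-\log K/\log(1/\gamma)}}{3K},\ \frac1{162\,\varepsilon^2}\Big\}\le N_\gamma(\varepsilon)\le\frac{\{CK\log^3K\,\log^2(e/\gamma)\}^{\lceil\log(2/\varepsilon)/\log(1/\gamma)\rceil}}{\varepsilon^2}.
$$

*Hence every limit point $\alpha$ of $\log N_\gamma(\varepsilon)/\log(1/\varepsilon)$ as $\varepsilon\to0$ satisfies*

$$
\alpha\asymp1+\frac{\log K}{\log(1/\gamma)}. \tag{4.1}
$$

*Moreover, $\alpha=(1+o(1))\log K/\log(1/\gamma)$ as $K\to\infty$, uniformly in $\gamma\in[1/2,1)$.*

This removes the factor $\log(1/(1-\gamma))$ from (1.2) and closes the gap in [14] up to a universal constant in the exponent. The same construction also selects actions.

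**Corollary 4.3.** *Suppose that (1.3) holds and all states are maximizing. There is a randomized policy whose expected return from $s_0$ is at least $V_0(s_0)-\varepsilon$, and which makes at most $KH^2B(\varepsilon)$ simulator calls per decision in expectation.*

## 5. Interactive proofs with a laconic prover

Consider an interactive proof for a language, with a verifier running in time polynomial in the input length $n$. On inputs in the language, some prover is accepted with probability at least $2/3$. On other inputs, every prover is accepted with probability at most $1/3$. The prover sends $r$ messages of prescribed lengths $b_1,\dots,b_r\ge1$, computable in polynomial time, with total length $b$. The verifier's messages may be polynomially long.

### 5.1 Public coins

**Theorem 5.1.** *If the proof has public coins, the language is decidable by a bounded-error randomized algorithm in time*

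$$
2^b\,(Cb/r)^{3r}\,\mathrm{poly}(n)\ \le\ 2^{O(b)}\,\mathrm{poly}(n). \tag{5.1}
$$

*The bound $2^{O(b)}\mathrm{poly}(n)$ also holds for nonempty messages of variable length whose total length is at most $b$.*

In particular, public-coin proofs with $O(\log n)$ prover bits capture exactly BPP, whatever the number of rounds. The bound of [10] gives this only for $O(\log n/\log\log n)$ bits.

Under the randomized exponential time hypothesis, Theorem 5.1 implies that no public-coin proof for 3-SAT on $v$ variables, or for its complement, has $o(v)$ prover bits. The bound of [10] excludes $o(v/\log v)$ bits. A satisfying assignment is a proof with $v$ bits, so under the same hypothesis the exponent $O(b)$ in (5.1) cannot be replaced by $o(b)$.

### 5.2 Private coins

As in [10], an NP oracle supplies the simulator when the coins are private. We use the theorem of Bellare, Goldreich and Petrank [2]: for every NP relation there is a probabilistic polynomial-time algorithm with an NP oracle which, on any instance having a witness, succeeds with probability bounded away from zero and, given success, returns an exactly uniform witness.

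**Theorem 5.2.** *If the proof has private coins, the conclusions of Theorem 5.1 hold for a randomized algorithm with an NP oracle.*

## 6. Proofs

**Proof of Lemma 2.1.** Let $\pi_a=e^{y_a}/\sum_{a'}e^{y_{a'}}$. For complex $v$ with $\|v\|\le2/5$,

$$
\Big|\sum_a\pi_ae^{v_a}-1\Big|\le e^{2/5}-1<\frac12 .
$$

Thus $G(y+v)-G(y)=\log\sum_a\pi_ae^{v_a}$ is analytic in $v$ on this set, with modulus at most $\log2<1$. For $\|v_i\|\le1$, put $v=\sum_{i\le j}\zeta_iv_i$ and apply Cauchy's estimate on the polydisc $|\zeta_i|\le2/(5j)$. This gives

$$
|G^{(j)}(y)[v_1,\dots,v_j]|\le(5j/2)^j\le(5e/2)^jj!\le7^jj!.
$$

For the second claim, let $\xi^1,\dots,\xi^j$ be independent copies of $\xi$. Let $\eta^1,\dots,\eta^j$ be independent vectors of uniform random signs. By orthogonality,

$$
\mathbb EF[\xi^1,\dots,\xi^j]^2\le\sigma^{2j}\sum_{a_1,\dots,a_j}F_{a_1\dots a_j}^2=\sigma^{2j}\,\mathbb EF[\eta^1,\dots,\eta^j]^2\le\sigma^{2j}\|F\|^2 .
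$$

Since $F[\bar\xi^{(j)}]$ is an average of such terms, the triangle inequality finishes the proof. ∎

**Proof of Proposition 2.2.** Put $\delta=q-z$ and $\bar\xi^{(0)}=1$. By the symmetry of $G^{(j)}(z)$,

$$
G^{(j)}(z)[\bar u^{(j)}(z)]=\sum_{i=0}^j\binom ji\,G^{(j)}(z)\big[\delta^{\otimes(j-i)}\otimes\bar\xi^{(i)}\big].
$$

Insert this in (2.2) and collect the terms with the same $i$:

$$
\widehat G_m(z)=\sum_{i=0}^m\frac{P_i[\bar\xi^{(i)}]}{i!},\qquad
P_i=\sum_{l=0}^{m-i}\frac{G^{(i+l)}(z)[\delta^{\otimes l}\otimes\,\cdot\,]}{l!}.
$$

The form $P_i$ is the Taylor polynomial of order $m-i$ of $G^{(i)}$ at $z$, evaluated at $q$. Taylor's theorem and Lemma 2.1 give

$$
\|G^{(i)}(q)-P_i\|\le\frac{7^{m+1}(m+1)!}{(m+1-i)!}\,\|\delta\|^{m+1-i}.
$$

The identity in (2.3) holds with $\mathrm{Rem}_m(z)=\sum_{i=0}^m(G^{(i)}(q)-P_i)[\bar\xi^{(i)}]/i!$. By the second part of Lemma 2.1,

$$
\|\mathrm{Rem}_m(z)\|_{L_2}\le7^{m+1}\sum_{i=0}^m\binom{m+1}i\|\delta\|^{m+1-i}\sigma^i\le\{7(\sigma+\|\delta\|)\}^{m+1}.\qquad∎
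$$

**Proof of Proposition 2.3.** Write $M=M_m$. If a median is more than $y\sigma$ from $q_a$, then so are at least $M/2$ of its inputs. By Chebyshev's inequality, a union bound and $K\le2^M$,

$$
\mathbb P(\|z_m-q\|>y\sigma)\le K2^My^{-M}\le(4/y)^M,\qquad y\ge1 .
$$

For $p=2(m+1)\le M/2$, integration gives

$$
\mathbb E\{\|z_m-q\|/(4\sigma)\}^p\le1+\frac p{M-p}\le2.
$$

Hence $\sigma+\|z_m-q\|$ has $L_p$ norm at most $(1+4\sqrt2)\sigma\le7\sigma$. The centre is independent of $x^1,\dots,x^\ell$, so Proposition 2.2 yields

$$
\|\mathrm{Rem}_m(z_m)\|_{L_2}\le(49\sigma)^{m+1}. \tag{6.1}
$$

In the difference $\Delta_\ell$, the degenerate terms of orders below $\ell$ cancel:

$$
\Delta_\ell=\frac{G^{(\ell)}(q)[\bar\xi^{(\ell)}]}{\ell!}-\mathrm{Rem}_\ell(z_\ell)+\mathrm{Rem}_{\ell-1}(z_{\ell-1}).
$$

Therefore $\|\Delta_\ell\|_{L_2}\le3(49\sigma)^\ell$.

The mean $\mu_m=\mathbb E\widehat G_m(z_m)$ does not depend on $\ell\ge m$. By (2.3) and (6.1), $\mu_m\to G(q)$. Since $\sum_\ell\mathbb E|\Delta_\ell|<\infty$,

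$$
\mathbb E\widetilde G=\mu_0+\sum_{\ell\ge1}(\mu_\ell-\mu_{\ell-1})=G(q).
$$

For $\sigma=1/300$,

$$
\|\widetilde G-G(q)\|_{L_2}\le49\sigma+\Big(\sum_{\ell\ge1}\frac{\mathbb E\Delta_\ell^2}{p_\ell}\Big)^{1/2}\le49\sigma+\Big(3\sum_{\ell\ge1}(98\sigma)^{2\ell}\Big)^{1/2}<1 .
$$

The number of copies is $M_L+L$, and $\mathbb EL=4/3$.

Finally, $G^{(j)}(z)[v_1,\dots,v_j]$ is the joint cumulant of the coordinates $v_{1,a},\dots,v_{j,a}$ when $a$ is drawn with probability proportional to $e^{z_a}$. The joint moments of all subsets of the $L$ vectors $x^i-z$ take $O(K2^L)$ operations. The moment–cumulant recursion over subsets takes $O(3^L)$ more, and the medians take $O(KM_L^2)$. ∎

**Proof of Lemma 3.1.** The map $\Phi_{s,\tau}$ is 1-Lipschitz in the maximum norm, and its value lies between the smallest and largest coordinates of its argument. This gives $U_h^0=0$ and $0\le U_h^t\le\bar V_h\le1$ by backward induction.

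With $\pi_a\propto e^{q_a/\tau}$,

$$
\frac{\partial}{\partial\tau}\{\tau G(q/\tau)\}=-\sum_a\pi_a\log(K\pi_a)\in[-\log K,0].
$$

Hence $|\Phi_{s,\tau}(q)-\Phi_{s,\tau'}(q)|\le|\tau-\tau'|\log K$ for all $\tau,\tau'\ge0$.

Let $U$ and $U'$ solve (3.1) with arbitrary parameters $(\rho,\tau)$ and $(\rho',\tau')$. Then

$$
|U_h(s)-U_h'(s)|\le|\tau-\tau'|\log K_h+\max_a\mathbb E_{h,s,a}\big[|\rho-\rho'|R+\gamma|U_{h+1}(S')-U'_{h+1}(S')|\big].
$$

By backward induction and (1.3),

$$
|U_h(s)-U'_h(s)|\le|\rho-\rho'|\,\bar V_h(s)+|\tau-\tau'|\sum_{l=h}^{H-1}\gamma^{l-h}\log K_l\le|\rho-\rho'|+\Lambda|\tau-\tau'|. \tag{6.2}
$$

Since $\Lambda\ge1$, we have $u_{t-1}-u_t=u_t(e^{1/\Lambda}-1)\le2\tau_t$. This proves the first inequality of the lemma and, with (6.2), the second. The third is (6.2) with $(\rho',\tau')=(1,0)$. ∎

**Proof of Theorem 3.2.** We prove (3.3) by backward induction on $h$, simultaneously for all $s$ and $t$. It is immediate for $h=H$ and for $t=0$.

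Assume it at stage $h+1$. Given $(R,S')$, the increment $D_i$ has mean

$$
(\rho_i-\rho_{i-1})R+\gamma\{U_{h+1}^i(S')-U_{h+1}^{i-1}(S')\},
$$

whose absolute value is at most $6\tau_i$ by Lemma 3.1. Its conditional variance is at most $\tau_i^2+\tau_{i-1}^2\le(1+e^2)\tau_i^2$. Thus $\mathbb ED_i^2\le45\tau_i^2$.

The means of the increments telescope. Because $\rho_0=0$ and $U_{h+1}^0=0$, we get $\mathbb Ex_a=q_h^t(s)_a$. We have $\tau_{t-j}=\tau_te^{j/\Lambda}$ and $\sum_{j\ge0}e^{-\theta j}\le2/\theta$, so (3.2) gives

$$
\operatorname{Var}(x_a)\le45\tau_t^2\sum_{j=0}^{t-1}\frac{e^{2j/\Lambda}}{w_j}\le\frac{90\tau_t^2}A\le\Big(\frac{\tau_t}{300}\Big)^2. \tag{6.3}
$$

The coordinates of $x$ are independent. Proposition 2.3 therefore applies to $o(s)x/\tau_t$ and gives (3.3) at stage $h$. By Lemma 3.1,

$$
\|Y_0^T(s_0)-V_0(s_0)\|_{L_2}\le2u_T+\tau_T\le3u_T\le\varepsilon/4 .
$$

For the cost, let $c_h^t$ be the supremum over $s$ of the expected number of simulator calls made by $Y_h^t(s)$. Let $\nu_h\lesssim\log K_h$ be the expected number of copies in (2.4). That number is drawn independently of the copies themselves, so

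$$
c_h^t\le\nu_hK_h\sum_{j=0}^{t-1}w_j\big(1+c_{h+1}^{t-j}+c_{h+1}^{t-j-1}\big).
$$

Put $\kappa=2/\Lambda+2\theta$. By (3.2), $\sum_{j\ge0}w_je^{-\kappa j}\le4A/\theta^2$. If $c_{h+1}^i\le\Gamma_{h+1}e^{\kappa i}$ for all $i\ge0$, with $\Gamma_{h+1}\ge1$, then

$$
c_h^t\le3\nu_hK_h\Gamma_{h+1}e^{\kappa t}\sum_{j\ge0}w_je^{-\kappa j}\le\frac{12A\nu_hK_h}{\theta^2}\,\Gamma_{h+1}e^{\kappa t}.
$$

Starting from $\Gamma_H=1$, we obtain for every $h$

$$
c_h^T\le e^{\kappa T}\prod_{l=0}^{H-1}\frac{12A\nu_lK_l}{\theta^2}.
$$

Finally, $e^{2T/\Lambda}\le(12e/\varepsilon)^2$, $e^{2\theta T}\le e^{2H}$ and $\theta^{-1}\le2+\Lambda\log(12/\varepsilon)/H$. This proves (3.4). ∎

**Proof of Theorem 4.1.** Run $Y_0^T(s_0)$ and stop it if it needs more than $10B(\varepsilon)$ calls. By the inequalities of Markov and Chebyshev, the probability of failure is at most $1/10+1/16<1/3$. Since $\Lambda\lesssim H\log K$, the upper bound follows from (3.4).

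For the lower bound, take a deterministic $K$-ary tree with rewards only at the last stage. In the null instance, all $K^H$ final state–action pairs have Bernoulli$(1/2)$ rewards. An algorithm making at most $N$ calls queries some pair at most $N/K^H$ times in expectation. Raise the mean at that pair to $1/2+3\varepsilon$. The value increases by $3\varepsilon$, so the two laws of the algorithm's observations must be at total variation distance at least $1/3$. By the chain rule, their Kullback–Leibler divergence is at most $36\varepsilon^2N/K^H$. Pinsker's inequality gives $N\ge K^H/(162\varepsilon^2)$. ∎

**Proof of Theorem 4.2.** Truncating at $H=\lceil\log(2/\varepsilon)/\log(1/\gamma)\rceil$ changes the value by at most $\gamma^H\le\varepsilon/2$. The truncated problem satisfies (1.3), with $\Lambda\lesssim\log K/(1-\gamma)$. Moreover,

$$
\frac{\log(24/\varepsilon)}H\le3\log(1/\gamma),\qquad \frac{\log(1/\gamma)}{1-\gamma}\le\log(e/\gamma).
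$$

Thus $1+\Lambda\log(24/\varepsilon)/H\lesssim\log K\,\log(e/\gamma)$. Apply Theorem 3.2 with accuracy $\varepsilon/2$, and stop the computation as in the preceding proof. This gives the upper bound.

For the first lower bound, let $d$ be the largest integer with $\gamma^d>2\varepsilon$. Take a deterministic $K$-ary tree of depth $d$ with absorbing leaves. Either all rewards vanish, or one uniformly chosen leaf pays $1-\gamma$ at every step. The values are $0$ and $\gamma^d$. The two runs agree until that leaf is queried, so $N/K^d\ge1/3$. The second lower bound follows from the Pinsker argument above, applied to a single state whose rewards are $1-\gamma$ times a Bernoulli variable.

The two bounds show that

$$
\max\Big\{2,\frac{\log K}{\log(1/\gamma)}\Big\}\le\alpha\le2+\frac{\log\{CK\log^3K\,\log^2(e/\gamma)\}}{\log(1/\gamma)} .
$$

For $\gamma\ge1/2$, the last numerator is at most $\log K+3\log\log K+O(1)$. For $\gamma<1/2$, it is $O(\log K+\log(1/\gamma))$. Both assertions about $\alpha$ follow. ∎

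**Proof of Corollary 4.3.** At stage $h$ and state $s$, average $KH^2$ copies of the vector $x$ with $t=T$. Choose an action $\hat a$ maximizing the average $\bar x$. A call to $Y_h^T(s)$ uses at least one copy, which gives the cost bound.

By (6.3), $\mathbb E\|\bar x-q_h^T(s)\|\le\tau_T/H$. Therefore

$$
\mathbb E\,q_h^T(s)_{\hat a}\ge\max_aq_h^T(s)_a-2\tau_T/H\ge U_h^T(s)-2\tau_T/H .
$$

Multiply by $\gamma^h$ and sum along the trajectory. The expected return $J$ of the policy satisfies

$$
J\ge\rho_TJ\ge U_0^T(s_0)-2\tau_T\ge V_0(s_0)-4u_T\ge V_0(s_0)-\varepsilon.\qquad∎
$$

**Proof of Theorem 5.1.** Let the states be the transcripts just before a prover message, and let the actions be the possible messages. The simulator appends the message and fresh verifier coins. At the last stage it returns the verifier's decision as the reward; all other rewards are zero. Add an initial stage with two identical actions to generate the verifier's opening message.

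With $\gamma=1$ and all states maximizing, (1.3) holds and $V_0(s_0)$ is the optimal acceptance probability. Each simulator call takes polynomial time. Here $H=r+1$ and $\Lambda\lesssim b$. The arithmetic–geometric mean inequality gives $\prod_hb_h\le(b/r)^r$, so

$$
B:=B(1/10)\le2^b(Cb/r)^{3r}\,\mathrm{poly}(b)=2^{O(b)}.
$$

The algorithm accepts if $Y_0^T(s_0)>1/2$. Each nontrivial recursive call at stage $h$ makes at least $K_h$ simulator calls. By Proposition 2.3 and $\mathbb E3^L<\infty$, the expected number of arithmetic operations is at most $B\,\mathrm{poly}(b)$.

It remains to control rounding. The tree of recursive calls, including its states and orders $L$, depends on the random draws and not on the computed numbers. We can therefore couple an exact computation with a rounded one.

Charge each call at least $3^L$ operations. Stop if the total charge exceeds 100 times the bound on its expectation, which happens with probability at most $0.01$. In a run that is not stopped, every $L$ is $O(b)$.

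Given the draws preceding a call, its exact output has mean in $[0,1]$ and variance at most 1. The expected number of calls is at most $2B+1$. By Chebyshev's inequality and a union bound, all exact outputs have absolute value at most $1+10\sqrt{2B+1}=2^{O(b)}$ with probability at least $0.99$.

On these two events, each output is obtained from the outputs of its children through affine maps of norm $2^{O(b)}$, coordinatewise medians, and the forms $G^{(j)}$ with $j=O(b)$. By Lemma 2.1, this map is $2^{O(b^2)}$-Lipschitz in the maximum norm on the unit neighbourhood of the exact inputs. It can be evaluated within $2^{-p}$ using $\mathrm{poly}(b,p)$ bit operations per arithmetic operation, provided the largest coordinate is subtracted before exponentiating. The recursion has depth at most $b+1$, so $p=O(b^3)$ keeps the total rounding error below $0.01$.

The exact estimator has $L_2$ error at most $1/40$, and the value is at least $1/6$ away from $1/2$. The total error probability is thus below $1/3$. This proves (5.1).

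For messages of variable length, let the prover send one symbol from $\{0,1,\mathrm{end}\}$ per stage, and reject if it exceeds its budget. After padding with idle stages, $H\le2b+1$ and $K_h=3$. The same argument gives time $2^{O(b)}\mathrm{poly}(n)$. ∎

**Proof of Theorem 5.2.** Again take transcripts as states. Under any prover strategy, the conditional law of the verifier's random tape given a transcript is uniform on the tapes consistent with that transcript. Define the simulator by drawing such a tape and running the verifier on the chosen prover message, to obtain its next message or its decision. By backward induction, (1.1) is then the optimal acceptance probability.

Consistency of a tape with a transcript is checkable in polynomial time, and every state that is reached has a consistent tape. Repeating the sampler of [2] until it succeeds implements the simulator exactly, in expected polynomial time with an NP oracle. Include this time in the stopping rule. The rest of the proof of Theorem 5.1 is unchanged. ∎
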